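\documentclass[12pt, reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\Am}{Am}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Linearization in Cremona groups of higher rank]{Linearization of finite subgroups of the plane Cremona group in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give pairs of embeddings of finite groups, among them $S_4$, into the plane
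Cremona group that stay non-conjugate in $Cr_3(\CC)$ and become conjugate in
$Cr_4(\CC)$. More generally, for a finite subgroup of $Cr_2(\CC)$ we find the
least $N$ for which it is conjugate in $Cr_N(\CC)$ to a group of projective
transformations. This number is $2$, $3$, $4$, $5$ or $\infty$. One series of
binary dihedral groups is left aside; for it we prove only that $N\geq4$.
\end{abstract}

\maketitle

\section{Introduction and the main result}

\subsection{}\label{question}
Iskovskikh \cite{Is2} proved that the linear action of $S_3\times\ZZ_2$ on the
plane and its action on the torus $T\colon(xyz=1)$ give non-conjugate subgroups
of $Cr_2(\CC)$. Adding variables gives embeddings
$Cr_2(\CC)\subset Cr_3(\CC)\subset\cdots$, and the difference disappears at
once: the action on $T$ becomes linear in $Cr_4(\CC)$ by \cite{LPR}, and
already in $Cr_3(\CC)$ by \cite{BBT}.

The same torus carries actions that behave differently. Let $n\geq2$ be prime
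to $3$, let $T[n]\simeq\ZZ_n^2$ be the $n$-torsion of $T$, and put
$G_n=T[n]\rtimes S_3$. Thus $G_2\simeq S_4$. This group has two natural actions.

\begin{description}
\item[(I) On the plane $P=\PP^2$] $T[n]$ acts by diagonal matrices and $S_3$
permutes the coordinates.
\item[(II) On the torus $T$] $T[n]$ acts by translations and $S_3$ permutes
the coordinates.
\end{description}

\begin{proposition}\label{pair}
These two embeddings of $G_n$ are conjugate in $Cr_4(\CC)$, but their images
are not conjugate in $Cr_3(\CC)$.
\end{proposition}

\subsection{}\label{main}
This is one case of a classification. For a finite group $G\subset Cr_2(\CC)$
let $\ell=\ell(G)$ be the least $N\geq2$ such that $G$ is conjugate in
$Cr_N(\CC)$ to a subgroup of $PGL_{N+1}(\CC)$. Put $\ell=\infty$ if there is no
such $N$. The groups with $\ell=2$ are listed in \cite{PSY}.

The group $G$ acts faithfully on a $G$-minimal rational surface $X$. By
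\cite{Is1}, $X$ is $\PP^2$, or $\FF_k$ with $k\neq1$, or a del Pezzo surface of
degree at most $6$ with $\pic(X)^G\simeq\ZZ$, or a conic bundle with
$\pic(X)^G\simeq\ZZ^2$ and $K_X^2\leq4$, $K_X^2\neq3$. We need some notation
for each type.

For $X=\PP^1\times\PP^1$ let $G'\subset G$ be the subgroup preserving both
rulings. Let $\alpha_1,\alpha_2\in H^2(G',\CC^*)$ be the obstructions to
lifting its actions on the two factors to $GL_2(\CC)$. Consider the following
condition, up to the order of the factors.
\begin{itemize}
\item[\bf(Q)] $G=G'$ and $\alpha_2=0$. The group $G$ does not act faithfully on
the first factor, and acts on the second as a dihedral group of order at least
$6$. The class $\alpha_1$ is non-zero on the subgroup $G_0$ of index $2$ that
acts on the second factor by rotations.
\end{itemize}

For $K_X^2=6$ we have $\Aut(X)=T\rtimes(S_3\times\ZZ_2)$. Put $A=G\cap T$ and
$\bar G=G/A$. The group $\bar G$ is transitive on the six lines of $X$, so it
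is $\ZZ_6$, $S_3$ or $S_3\times\ZZ_2$.

Put $\omega=e^{2\pi i/3}$. Let $X_4$ be the quartic del Pezzo surface with
affine equations
\begin{equation}\label{quartic}
\lambda_0\lambda_2=\lambda_1+\lambda_3,\qquad
\lambda_1\lambda_3=\lambda_0+\lambda_2,
\end{equation}
and with the action of $\ZZ_3\rtimes\ZZ_4$ generated by
$\sigma\colon\lambda_j\mapsto\omega^{(-1)^j}\lambda_j$ and
$\beta\colon\lambda_j\mapsto\lambda_{j+1}$, $j\in\ZZ_4$.

Finally, a conic bundle $X$ is in the \emph{binary dihedral series} if
$n=6-K_X^2$ is odd, $n\geq5$, the group $G$ is binary dihedral of order $4n$,
and its central involution fixes an irreducible rational bisection pointwise.

\begin{theorem}\label{thm}
Let $G\subset Cr_2(\CC)$ be finite and let $X$ be a $G$-minimal model.
\begin{itemize}
\item[(a)] If $X=\PP^2$, or $X=\FF_k$ with $k\geq2$, or $K_X^2=5$, then
$\ell\leq3$.
\item[(b)] Let $X=\PP^1\times\PP^1$. Then $\ell<\infty$ if and only if either
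$G\neq G'$ and $\alpha_1=\alpha_2=0$, or $G=G'$ and $\alpha_1,\alpha_2$
generate a cyclic group. In these cases $\ell=5$ if {\rm(Q)} holds, and
$\ell\leq3$ otherwise.
\item[(c)] Let $K_X^2=6$. If $A=1$, then $\ell\leq3$. If $A\neq1$, then
\[
\ell=\begin{cases}
4&\text{if $\bar G=S_3$ and $|A|$ is prime to $3$,}\\
5&\text{if $\bar G\neq S_3$ and $|A|$ is prime to $6$,}\\
\infty&\text{otherwise.}
\end{cases}
\]
\item[(d)] If $K_X^2\leq4$, then $\ell\geq4$. For $X_4$ we have $\ell=4$. If
$X$ is not $X_4$ and is not in the binary dihedral series, then $\ell=\infty$.
\end{itemize}
\end{theorem}

Together with \cite{PSY}, this determines all finite subgroups of $Cr_2(\CC)$
with $\ell=3$, without exception. It also gives a uniform bound.

\begin{corollary}
Outside the binary dihedral series, $\ell(G)<\infty$ implies $\ell(G)\leq5$.
\end{corollary}

The bound is attained by $\ZZ_2^2\times S_3$ acting factorwise on
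$\PP^1\times\PP^1$, and by $\ZZ_7\rtimes\ZZ_6$ acting on $T$. We do not decide
whether $\ell$ is finite for the binary dihedral series.

\subsection{Commentary}
Actions on del Pezzo surfaces are classified up to conjugacy in $Cr_2(\CC)$ in
\cite{CTZ}. Bogomolov and Prokhorov \cite{BP} found a cohomological
obstruction to $\ell<\infty$, and Prokhorov \cite{Pr} described the minimal
surfaces on which it vanishes. Both $X_4$ and the binary dihedral series come
from his list. Finiteness of $\ell$ was proved for the action (II) of $S_4$ by
Hassett and Tschinkel \cite{HT}, and for $X_4$ by Tschinkel and Zhang
\cite{TZ}. Both proofs use universal torsors, and so do two of our
constructions. Passing to a quotient of the torsor in order to save variables
is an idea of Shepherd-Barron \cite{SB}. The construction in degree $5$ is
classical, and for quadrics the bound $\ell\leq3$ was known in some cases
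\cite{BBT}.

The main point of the theorem is the exact values $4$ and $5$. The lower
bounds rest on Iritani's blow-up formula for quantum cohomology \cite{Ir1}.
Its use in birational geometry is due to Katzarkov, Kontsevich, Pantev and Yu
\cite{KKPY}. Cavenaghi, Katzarkov and Kontsevich \cite{CKK} combined it with
group actions, fixed loci and monodromy. They proved in particular that
$\ell\neq3$ for $G$-minimal cubic surfaces, and \ref{lower} extends this.
Our other lower bounds concern varieties with semisimple quantum cohomology,
and use the permutation action of $G$ on its idempotents. For $S_4$ even this
is not enough. There we twist by a cover of an abelian surface, which lets us
avoid the orbifold blow-up formula conjectured in \cite{CKK}.

\subsection{}\label{facts}
We write $Y\sim Y'$ if there is a $G$-equivariant birational map. The spaces
$\Aff^k$ and $\PP^k$ carry the trivial action unless another one is specified.
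So $\ell$ is the least $N$ with $X\times\PP^{N-2}\sim\PP(V)$ for some projective
representation $V$. We use the following standard facts. In (F1) and (F2), $G$
acts faithfully on an irreducible variety $Y$.

\smallskip
(F1) A $G$-vector bundle of rank $k$ on $Y$ is equivariantly trivial over the
generic point (Hilbert's Theorem 90). So its total space is
$\sim Y\times\Aff^k$, and its projectivization is $\sim Y\times\PP^{k-1}$.

(F2) Let $G$ act on a torus $S$ by group automorphisms. Equivariant
$S$-torsors over the generic point of $Y$ are classified by
$H^1(G,S(\CC(Y)))$. This group vanishes if the character lattice of $S$ is a
direct summand of a permutation lattice. If $\dim S\leq2$, then
$Y\times S\sim Y\times\PP^{\dim S}$, since tori of dimension at most $2$ are
rational over any field \cite{Vo}.

(F3) For $Y$ smooth and projective and $H\subset G$, let
$\Am(Y,H)\subset H^2(H,\CC^*)$ be the group of obstructions to linearizing
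$H$-invariant line bundles. It is a stable birational invariant \cite{BCDP}.
It vanishes if $H$ has a fixed point. For $\PP(V)$ it is generated by the
restriction of the class of $V$, and the order of this class divides $\dim V$.

(F4) For abelian groups, the existence of a fixed point on a smooth projective
model is a stable birational invariant \cite[Appendix]{RY}. If $\ell<\infty$,
then no element $g\neq1$ fixes a curve of positive genus on $X$ pointwise
\cite{BP}.

(F5) An equivariant birational map of smooth projective varieties is a chain
of blow-ups and blow-downs of smooth projective varieties along smooth
invariant centers. The centers can be taken outside any invariant open set on
which the map is an isomorphism \cite{AKMW}.

\subsection{}\label{quantum}
Let $G$ act on a smooth projective variety $Y$. Here $Y$ may be disconnected
and the action need not be faithful. Consider the big quantum product
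$\star_\tau$ on $H^*(Y)=H^*(Y,\CC)$, where $\tau$ is the general element of
$H^{\ev}(Y)^G$. Identify the Novikov variables $Q^d$ and $Q^{d'}$ whenever $d$
and $d'$ give the same linear form on $H^2(Y)^G$. The structure constants then
lie in an integral domain of formal series in $Q$ and $\tau$, and $G$ acts by
algebra automorphisms.

Extend scalars to an algebraically closed field containing the ring generated
by the structure constants. Let $\Sigma(Y)$ be the finite $G$-set of primitive
idempotents of the commutative algebra $H^{\ev}(Y)$. The \emph{type} of
$e\in\Sigma(Y)$ is the pair
$(\dim e\star H^{\ev},\ \dim e\star H^{\mathrm{odd}})$, and its \emph{rank} is
the sum of these numbers. These data do not depend on the field.

\begin{proposition}\label{blowup}
Let $\widetilde Y$ be the blow-up of $Y$ along a smooth invariant subvariety
$Z$ of codimension $r\geq2$. As a $G$-set with types, $\Sigma(\widetilde Y)$ is
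the disjoint union of $\Sigma(Y)$ and $r-1$ copies of $\Sigma(Z)$.
\end{proposition}

\begin{proof}
We may assume that $G$ is transitive on the components of $Z$. Let $D$ be the
exceptional divisor, and let $\varphi\colon\widetilde Y\to Y$ and
$\imath\colon Z\to Y$ be the natural maps. We recall Iritani's theorem
\cite[Theorems 1.1 and 5.18]{Ir1}; see also \cite[\S\S1--2]{Ir2}. Let
$\mathcal R$ be the ring of formal series in the Novikov variables $Q$ of $Y$
and in $\tilde\tau\in H^*(\widetilde Y)$, whose coefficients are Laurent
polynomials in a root of a variable $q$. Send the Novikov variables of
$\widetilde Y$ and of $Z$ to
\[
Q^{\varphi_*d}q^{-D\cdot d}\quad\text{and}\quad
Q^{\imath_*d}q^{-c_1(N_{Z/Y})\cdot d/(r-1)}.
\]
Then there is a formal, parity-preserving change of variables
$\tilde\tau\mapsto(\tau,\varsigma_1,\dots,\varsigma_{r-1})$ over $\mathcal R$
whose Jacobian is an isomorphism of algebras
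\begin{equation}\label{iritani}
(H^*(\widetilde Y),\star_{\tilde\tau})\simeq(H^*(Y),\star_\tau)\times
\prod_j(H^*(Z),\star_{\varsigma_j}).
\end{equation}
The values $\tau^\circ,\varsigma_j^\circ$ at $Q=\tilde\tau=0$ have constant
components in $H^2$. The construction is $G$-equivariant, also for
disconnected $Z$ \cite[Theorem 5.2]{Fay}.

Identify the Novikov variables as above and restrict $\tilde\tau$ to even
invariant classes. Then \eqref{iritani} is an equivariant isomorphism over a
domain. The differences $\tau-\tau^\circ\in H^{\ev}(Y)^G$ and
$v_j=\varsigma_j-\varsigma_j^\circ\in H^{\ev}(Z)^G$ are independent formal
variables. It remains to check that each ring of structure constants maps
injectively to this domain.

For $\widetilde Y$ this holds because
$H^2(\widetilde Y)^G=H^2(Y)^G\oplus\CC D$. Consider $Z$, with parameter
$\varsigma$. By the divisor, unit and dimension axioms, its ring of structure
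constants consists of series
\[
\sum_dQ^de^{\varsigma\cdot d}P_d(\varsigma),
\]
where $P_d$ is a polynomial in the components of $\varsigma$ of degree at
least $4$. Only finitely many $d$ have a given degree with respect to an
invariant ample class on $Y$. Substitute $\varsigma=\varsigma_j^\circ+v_j$. The
series $e^{v_j\cdot d}$ for distinct $d$ are linearly independent over the
polynomials, so a non-zero series stays non-zero. The same argument applies
to $Y$.
\end{proof}

\begin{lemma}\label{fibration}
Let $B$ be a connected smooth projective $G$-variety without rational curves,
and put $b=\dim H^*(B)$.
\begin{itemize}
\item[(i)] If $\pi\colon Y\to B$ is equivariant and $e\in\Sigma(Y)$, then
$e\star H^*(Y)$ is a direct summand of $H^*(Y)$ as a module over the classical
ring $H^*(B)$. If $H^*(Y)$ is free, then $b$ divides the rank of $e$.
\item[(ii)] Suppose that $Y$ has no odd cohomology and that its quantum algebra
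at $\tau=0$ is semisimple, with $G$-set of primitive idempotents $\Sigma_0$.
Then $\Sigma(Y\times B)\simeq\Sigma_0$, and all ranks equal $b$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) All evaluation maps of genus $0$ stable maps agree after composition with
$\pi$. So a class pulled back from $B$ can be moved from one marked point to
another. By the unit axiom, quantum multiplication by it is classical. The
last assertion holds because $H^*(B)$ is a local ring.

(ii) At $\tau=0$ the algebra of $Y\times B$ is the tensor product of the
algebra of $Y$ and the classical ring $H^*(B)$. Its idempotents lift uniquely,
hence equivariantly, to formal series in $\tau$. The lifts have rank $b$, so
they are primitive by (i).
\end{proof}

\subsection{}\label{count}
Let $s(Y)$ be the number of $G$-fixed elements of rank one in $\Sigma(Y)$. We
compute it by Lemma \ref{fibration}(ii), with $B$ a point.

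For any action on $\PP^N$ there are $N+1$ idempotents, all fixed and of rank
one. A curve of genus $g\geq1$ has one idempotent, of type $(2,2g)$. If $G$
preserves the factors of $(\PP^1)^3$, then $s=8$.

Let $K_X^2=6$ and $\bar G=S_3$. By \cite{Ba,Gi}, the quantum algebra of $X$ at
$\tau=0$ is the Jacobian ring of the function $Q\sum_{i\neq j}u_i/u_j$ on
$(\CC^*)^3/\CC^*$. The six monomials correspond to the six lines, so $S_3$
permutes the $u_i$. The critical points are
\[
(1:\pm1:\pm1),\qquad(1:\omega:\omega^2),\qquad(1:\omega^2:\omega).
\]
Their number is $\dim H^*(X)=6$, so the algebra is semisimple. Only $(1:1:1)$
is fixed. Hence the algebra of $X\times\PP^1$ at $\tau=0$ is semisimple, and
$s(X\times\PP^1)=2$.

Finally, let $Y$ be a threefold, and blow up a smooth invariant center. Let
$\nu$ be the number of its $G$-invariant components that are points or
rational curves. Proposition \ref{blowup} gives
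\begin{equation}\label{s}
s(\widetilde Y)=s(Y)+2\nu.
\end{equation}

\section{Proof of the main result}

\subsection{}
We go through the minimal surfaces by degree. The upper bounds are explicit
constructions. To prove $\ell\neq3$ we factor a birational map
$\PP(V)\dashrightarrow X\times\PP^1$ by (F5) and count idempotents along the
chain. In all cases where we claim $\ell\geq4$, the value $\ell=2$ is excluded
by \cite{PSY}.

\subsection{The case $K_X^2\leq4$: the lower bound}\label{lower}
Blow-ups of threefolds add only idempotents of types $(1,0)$ and $(2,2g)$ with
$g\geq1$. So the number of idempotents of type $(a,0)$ with $a\geq2$ is a
birational invariant of $G$-threefolds. It is zero for $\PP(V)$. The variety
$Y=X\times\PP^1$ has no odd cohomology, so it is enough to show that its
quantum algebra is not semisimple.

The surface $X$ deforms to a blow-up of $\PP^2$ at $9-K_X^2\geq5$ general
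points. Let $h,e_0,e_1,\dots$ be the standard basis of the Picard group. If $X$
is a conic bundle, we can arrange that the fiber class is $h-e_0$. Indeed, we
can contract components of fibers to reach $\FF_k$ with $k$ odd, and then
deform $\FF_k$ to $\FF_1$. In both cases the roots
\[
e_1-e_2,\quad e_2-e_3,\quad e_3-e_4,\quad h-e_0-e_1-e_2
\]
are orthogonal to $\pic(X)^G$. They span a system of type $D_4$. The
reflections in them come from permutations of the points and from a quadratic
transformation. By deformation invariance they preserve the Gromov--Witten
invariants of $Y$ (compare \cite{GP}). They also fix $H^*(Y)^G$. So $W(D_4)$
acts on the quantum algebra of $Y$.

If this algebra were semisimple, $H^*(Y)$ would be a permutation
representation of $W(D_4)$. Restrict it to the quaternion group
$Q_8\subset W(D_4)$, which acts on the span of the roots by quaternion
multiplication. Then $H^*(Y)$ is a sum of trivial representations and four
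copies of the irreducible two-dimensional one. Since $-1\in Q_8$ acts
non-trivially, some orbit of $Q_8$ on the basis is free. Then all characters
of $Q_8$ occur in $H^*(Y)$, a contradiction. So $\ell\geq4$.

\subsection{The case $K_X^2\leq4$: del Pezzo surfaces}
By (F4) and \cite[Theorem 1.2]{Pr}, $\ell=\infty$ unless $X$ is the surface
\[
x_1^2+\omega x_2^2+\omega^2x_3^2+x_4^2=x_1^2+\omega^2x_2^2+\omega x_3^2+x_5^2=0
\]
and $G$ is generated by the maps sending $(x_1,\dots,x_5)$ to
$(x_2,x_3,x_1,\omega x_4,\omega^2x_5)$ and to $(x_1,x_3,x_2,-x_5,x_4)$. The
substitution
\begin{gather*}
x_{k+1}=-2+\omega^k(\lambda_0+\lambda_2)+\omega^{2k}(\lambda_1+\lambda_3),
\qquad k=0,1,2,\\
x_4=\sqrt{-3}\,(\lambda_0-\lambda_2),\qquad
x_5=\sqrt{-3}\,(\lambda_1-\lambda_3)
\end{gather*}
identifies this $G$-surface with $X_4$. It remains to prove the following.

\begin{lemma}
$X_4\times\PP^2$ is $G$-birational to a linear representation of dimension $4$.
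\end{lemma}

\begin{proof}
Let $R=\CC[x]/(x^3-1)$, and let $S=R^*/\CC^*$, a two-dimensional torus. Put
$\varepsilon_j=(-1)^j$ and $f_j=1+\lambda_jx^{\varepsilon_j}$ for $j\in\ZZ_4$.
On the open set where all $\lambda_j^3\neq-1$, the equations \eqref{quartic}
say exactly that $f_0f_2=f_1f_3$ in $S$. Therefore
\[
Y=\{(p_j)\in S^4\ :\ \text{each $p_jp_{j+1}$ has the form
$1+\lambda_jx^{\varepsilon_j}$ in $S$}\}
\]
is an $S$-torsor over this open subset of $X_4$. Here $\theta\in S$ acts by
$p_j\mapsto\theta^{\varepsilon_j}p_j$. In particular $Y$ is irreducible. The
action of $G$ lifts to $Y$:
\[
\sigma\colon p_j(x)\mapsto p_j(\omega x),\qquad
\beta\colon p_j(x)\mapsto p_{j+1}(x^{-1}).
\]
On $S$ the corresponding actions are $\theta(x)\mapsto\theta(\omega x)$ and
$\theta(x)\mapsto\theta(x^{-1})^{-1}$.

The section $(1,f_0,f_1/f_0,f_3)$ is $\sigma$-equivariant. The element $\beta$
exchanges the characters $\theta(\omega)/\theta(1)$ and
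$\theta(1)/\theta(\omega^2)$, which form a basis. So the class of the torsor in
$H^1(G,S(\CC(X_4)))$ vanishes on both Sylow subgroups, and hence is zero. By
(F2), $Y\sim X_4\times S\sim X_4\times\PP^2$.

Near the point $(1,1,1,1)\in Y$ write
$p_j=1+a_jx^{-\varepsilon_j}+b_jx^{\varepsilon_j}$. The equations of $Y$ say
that $x^{-\varepsilon_j}$ does not occur in $p_jp_{j+1}$, that is,
\[
a_j+b_{j+1}+a_{j+1}b_j=0,\qquad j\in\ZZ_4.
\]
This system is linear in the $b_j$, with determinant $\pm(1-a_0a_1a_2a_3)$. So
the $a_j$ are birational coordinates on $Y$. The group acts on them linearly,
by $a_j\mapsto\omega^{-\varepsilon_j}a_j$ and $a_j\mapsto a_{j+1}$.
\end{proof}

\subsection{The case $K_X^2\leq4$: conic bundles}
Suppose that $\ell<\infty$. There are $r=8-K_X^2\geq4$ singular fibers. Let
$G_F$ be the kernel of the action on the base. The analysis below follows
\cite[\S8]{Pr}, with one further obstruction.

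\begin{lemma}\label{central}
If $\iota\in G_F$ is an involution that is central in $G$, then $X^\iota$ has a
$G$-invariant irreducible component.
\end{lemma}

\begin{proof}
Let $X\times\PP^m\sim\PP(V)$. The group $\pic(X)^G$ is generated by $K_X$ and
the fiber class, and $K_X$ is linearized. By (F3), $V$ may be taken to be a
representation of $G\times_{PGL_2}SL_2$, formed using the action on the base.
The element $(\iota,1)$ is central in this group. So its two eigenspaces $V_\pm$
are invariant. Blow up $\PP(V_+)$. The divisor $\PP(V_+)\times\PP(V_-)$ over it
is irreducible, invariant, and fixed pointwise by $\iota$. The rational map to
$X$ is defined at its generic point and sends it into $X^\iota$.
\end{proof}

By minimality, the components of each singular fiber are exchanged by some
$g\in G$. At the node, in coordinates along the components, the differential
of $g$ is $(u,v)\mapsto(\lambda v,\mu u)$. On the base $g$ has multiplier
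$\lambda\mu$, say of order $d$. Thus $g^d$ is an involution in $G_F$, and it
exchanges the components if and only if $d$ is odd.

Let $1\neq h\in G_F$. If $h$ preserves both components of a singular fiber, it
has eigenvalues $\mu,\mu^{-1}\neq1$ at the node, and one more fixed point on
each component. So the fixed locus of $h$ consists of such nodes and of a
smooth double cover of the base. This cover is branched exactly at the fibers
whose components $h$ exchanges. By (F4) there are $0$ or $2$ such fibers. Let
$N\subset G_F$ be the subgroup preserving all components. It is normal in $G$,
and it is cyclic because it embeds in $\CC^*$ at a node.

Suppose that $N\neq1$. Then $N$ fixes two disjoint sections, which meet
different components of every singular fiber. The group $G$ exchanges these
sections. An element of $G_F\setminus N$ would exchange them too, and hence
would exchange the components of all $r\geq4$ fibers. So $G_F=N$, and the
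involution $\iota=g^d$ is central. By Lemma \ref{central}, $G$ fixes a node, so
it acts cyclically on the base. Then at most two fibers have a stabilizer
larger than $G_F$, whereas all singular fibers do. This is a contradiction.

So $N=1$, and $G_F$ is $\ZZ_2$ or $\ZZ_2^2$. In the second case its three
involutions exchange the components of only three fibers in all. At a fourth
node $G_F$ would embed in $\CC^*$, which is impossible. Hence
$G_F=\langle\iota\rangle$, and $\iota$ fixes an irreducible rational bisection
$C$. Write the map from $C$ to the base as $t=u^2$.

The group $G/G_F$ acts faithfully on both curves and preserves
$\{0,\infty\}$. It does not contain $u\mapsto-u$, so its rotations form a
cyclic group of odd order $n$. Take a singular fiber over $t_0\neq0,\infty$ and
an element $g$ exchanging its components. Then $d$ is even, so $g$ acts on $C$
as a reflection $u\mapsto c/u$, and $g^2=\iota$. Since $g$ exchanges the two
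points of $C$ over $t_0$, we have $t_0=-c$. The $n$ reflections are all
conjugate, so $r=n+2$. Also $G=\ZZ_n\rtimes\langle g\rangle$ is binary
dihedral. Since $K_X^2\neq3$, we get $n\geq5$. This proves (d).

\subsection{The case $K_X^2=5$}
Here $X=\overline M_{0,5}$ and $G\subset S_5$. The space $\PP(\CC^5/\CC)$ of
five points on $\Aff^1$ modulo affine maps is birational to
$\overline M_{0,6}$. The generic fiber of $\overline M_{0,6}\to X$ descends to
a conic over $\CC(X)^G$ with a divisor of degree $5$. This conic is a line, so
$X\times\PP^1\sim\PP(\CC^5/\CC)$.

\subsection{The case $K_X^2=6$}\label{six}
If $A=1$, then $\ell=2$ for $\bar G=\ZZ_6$ and $\bar G=S_3$ \cite{PSY}, and
$\ell=3$ for $\bar G=S_3\times\ZZ_2$ \cite{Is2,BBT}. Let $A\neq1$. Since
$\pic(X)^G=\ZZ K_X$, we have $\Am(X,G)=0$. So if $X\times\PP^m\sim\PP(V)$, we
may take $V$ linear. By (F4), every abelian subgroup then has a fixed point
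on $X$.

Let $\rho\in G$ lift an element of order $3$ of $\bar G$. Its fixed points lie
in $T$, where $A$ acts freely. If $3$ divides $|A|$, then $\rho$ commutes with
a non-trivial element of $A$, so $\ell=\infty$. If $\bar G\neq S_3$, then
$\bar G$ contains the inversion of $T$. A lift of it also has fixed points only
in $T$, and commutes with $A\cap T[2]$. So $\ell=\infty$ if, in addition, $|A|$
is even. From now on we exclude these cases.

The element $\rho$ has exactly three fixed points on $T/A$. The $2$-group
$\bar G/\langle\rho\rangle$ fixes one of them. Take a point of $T$ above it as
the origin. Then $G=A\rtimes\bar G$, where $\bar G$ acts by group
automorphisms.

\subsubsection{The subcase $\bar G\neq S_3$}
Here $\bar G\supset\ZZ_6$. For $1\neq\zeta\in\ZZ_6$, the endomorphism $1-\zeta$
of $T$ has degree $1$, $3$ or $4$, so it is invertible on $A$. Hence every
non-trivial character of $A$ has at least six conjugates. This gives
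$\dim V\geq6$ and $\ell\geq5$.

The toric description of $X$ gives a $\bar G$-equivariant exact sequence
\[
1\to S\to(\CC^*)^6\to T\to1.
\]
The coordinates correspond to the lines, and $S$ has character lattice
$\pic(X)$. The sequence splits over $A$. As $|A|$ is prime to $|\bar G|$, we can
make the splitting equivariant by averaging. Then $G$ acts linearly on $\CC^6$,
and $(\CC^*)^6\to T$ is a $G$-equivariant $S$-torsor.

The lattice $\pic(X)$ is generated by the two classes $h,h'$ giving morphisms
to $\PP^2$ and the three conic classes $c_i$. The only relation is
$h+h'=c_1+c_2+c_3$. The invariant functional $h,h'\mapsto2$, $c_i\mapsto1$
splits off this relation. So $\pic(X)\oplus\ZZ$ is a permutation lattice, and
by (F2) the torsor is generically trivial. The scalars lie in $S$, and
$S/\CC^*$ has character lattice $K_X^\perp=A_2\oplus A_1$. Applying (F2) to the
two summands, we get
\[
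\PP(\CC^6)\sim X\times S/\CC^*\sim X\times\PP^3.
\]
Thus $\ell=5$.

\subsubsection{The subcase $\bar G=S_3$}\label{Gn}
For a prime $p\neq3$ the $S_3$-module $T[p]$ is irreducible. Hence $A=T[n]$,
and we have the action (II) of $G_n$. Consider the map
\[
\mu\colon P\dashrightarrow T,\qquad
\mu(x_1:x_2:x_3)=(x_1^3,x_2^3,x_3^3)/(x_1x_2x_3).
\]
If $3k\equiv1\bmod n$, then $\mu^k$ is $G$-equivariant. Dividing by it, we get
$X\times P\sim T_0\times P$, where $T_0$ is the torus $T$ with $G$ acting
through $S_3$. By (F1) and (F2),
\[
X\times\PP^2\sim X\times P\sim P\times\PP^2\sim\PP(\CC^3\oplus\CC^2).
\]
So $\ell\leq4$, and the actions (I) and (II) are conjugate in $Cr_4(\CC)$. Also
$P\times\PP^1\sim\PP(\CC^3\oplus\CC)$. So to prove (c) and Proposition
\ref{pair}, it remains to exclude $X\times\PP^1\sim\PP(V)$. Suppose that this
holds.

If $A'\subset A$ is $\rho$-stable, the non-trivial characters of $A'$ form
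$\rho$-orbits of length $3$. This has three consequences.

First, $V$ is the sum of an irreducible representation of dimension $3$ and a
character. So $\PP(V)$ has exactly one fixed point, while $X\times\PP^1$ has
none.

Second, on a smooth threefold with a faithful action, the tangent space at a
fixed point is irreducible. So the point is isolated and lies on no
one-dimensional center, and blowing it up lowers the number of fixed points by
one.

Third, $A$ acts faithfully on any smooth invariant irreducible curve in such a
threefold. Indeed, the two normal weights of the kernel form a $\rho$-stable
set, so they are trivial.

Factor the map from $\PP(V)$ to $X\times\PP^1$. Let $a$ be the number of fixed
points blown up, minus the number blown down. Define $c$ in the same way for
invariant irreducible rational curves. Counting fixed points gives $a=1$. By
\ref{count}, $2=4+2a+2c$. Thus
\begin{equation}\label{ac}
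a=1,\qquad c=-2.
\end{equation}
If $n\geq4$, then $A\simeq\ZZ_n^2$ cannot act faithfully on $\PP^1$. So $c=0$,
a contradiction.

\subsection{The case $K_X^2=6$, $G=S_4$}
Now $n=2$ and invariant rational curves can occur. We construct a second count
that contradicts \eqref{ac}. The two faithful three-dimensional
representations of $S_4$ differ by a character. So by (F1) we may take
$V=\CC^3\oplus\CC$, with the action (I) on $\CC^3$.

\subsubsection{}
Let $E$ be the smooth cubic $x^3+y^3+z^3=xyz$, on which $S_3$ acts by
permuting coordinates. Let $B\simeq E\times E$ be the surface of triples in
$E^3$ whose sum is a line section. Sending a triple to its line gives a finite
$S_3$-equivariant map $(l_1:l_2:l_3)\colon B\to\PP^2$ of degree $6$.

The curve $D_i=(l_i=0)$ consists of triples whose line passes through the
$i$-th coordinate point. This point lies neither on $E$ nor on an inflectional
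tangent, so $D_i$ is smooth. The coordinate lines are transversal to $E$, so
the $D_i$ meet pairwise transversally. They have no common point. Each has
$D_i^2=6$ and genus $4$. So $\Delta=D_1\cup D_2\cup D_3$ has $18$ nodes, and its
smooth part has Euler characteristic $-54$. Put $B^\circ=B\setminus\Delta$; then
$\chi(B^\circ)=36$.

Let $M\subset B\times P$ be defined by $(x_1^2:x_2^2:x_3^2)=(l_1:l_2:l_3)$. This
is a smooth connected $G$-surface with $M/A=B$, and $A$ acts freely on the
preimage $M^\circ$ of $B^\circ$. Neither $B$ nor $M$ contains a rational curve.
We have
\[
\dim H^*(B)=16,\qquad\dim H^*(M)\geq\chi(M)=4\cdot36-2\cdot54+18=54.
\]

For a smooth projective $G$-variety $Y$ put $Y^\circ=(Y\times M^\circ)/A$. This
is an $S_3$-variety, smooth and projective over $B^\circ$. Choose a smooth
projective equivariant compactification $\widehat Y$. Let $\Phi(Y)$ be the
number of $S_3$-fixed idempotents of rank $16$ in $\Sigma(\widehat Y)$.

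\begin{lemma}\label{phi}
The number $\Phi(Y)$ does not depend on $\widehat Y$. For the blow-up along a
smooth invariant center $Z$ of codimension $r$ we have
$\Phi(\widetilde Y)=\Phi(Y)+(r-1)\Phi(Z)$.
\end{lemma}

\begin{proof}
The boundary $\widehat Y\setminus Y^\circ$ contains no invariant irreducible
subvariety. Otherwise, blowing it up would give an invariant divisorial
valuation. Its center on $B$ would be invariant and irreducible, and would lie
in $\Delta$ because $Y^\circ\to B^\circ$ is proper. So the center would lie in
all three $D_i$, which is impossible.

By (F5), two compactifications are connected by blow-ups with centers in the
boundary. These centers have no invariant components, so by Proposition
\ref{blowup} they contribute no fixed idempotents. For the second assertion,
choose $\widehat Y$ so that the closure of $Z^\circ$ is smooth, and apply
Proposition \ref{blowup} again.
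\end{proof}

\begin{lemma}\label{values}
\begin{itemize}
\item[(i)] $\Phi(\mathrm{point})=1$, $\Phi(\PP(V))=4$ and
$\Phi(X\times\PP^1)=2$.
\item[(ii)] If $Z$ has no $G$-invariant component, then $\Phi(Z)=0$.
\item[(iii)] If $\Gamma$ is a smooth rational curve with a faithful action of
$G$, then $\Phi(\Gamma)\leq1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) On each of these varieties $Y$ the action extends to $T\rtimes S_3$. The
map $\mu$ of \ref{Gn} gives a $G$-equivariant morphism $\mu\colon M^\circ\to T$.
The map $(y,m)\mapsto(\mu(m)^{-1}y,m)$ identifies $Y^\circ$ with
$Y\times B^\circ$. So we can take $\widehat Y=Y\times B$, and use Lemma
\ref{fibration}(ii) and \ref{count}.

(ii) We may assume that $G$ is transitive on the components. Let $H\neq G$ be
the stabilizer of a component $Z_1$. If $H$ does not surject onto $S_3$, then
$Z^\circ$ has no invariant component. If it does, then $H\cap A=1$ and
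$Z^\circ\simeq Z_1\times M^\circ$. Take $\widehat Z=Z_1\times M$. By Lemma
\ref{fibration}(i), every rank is at least $54$.

(iii) The $G$-curve $\Gamma$ is unique up to isomorphism. It is the conic
$z_1^2+z_2^2+z_3^2=0$ in $P$. Putting $z_i=x_iw_i$, we see that $\Gamma^\circ$
is compactified by
\[
\widehat\Gamma=(l_1w_1^2+l_2w_2^2+l_3w_3^2=0)\subset B\times\PP^2.
\]
This divisor is ample, and it is smooth because $\Delta$ has normal crossings.
By the Lefschetz theorem $b_2(\widehat\Gamma)=7$, so
$\dim H^{\ev}(\widehat\Gamma)=16$. The class $1$ and the hyperplane class of
$\PP^2$ are independent over $H^{\ev}(B)$, as one sees by pushing forward to
$B$. So $H^{\ev}(\widehat\Gamma)$ is free of rank two over the local ring
$H^{\ev}(B)$. By Lemma \ref{fibration}(i) there are at most two primitive
idempotents.

The fibers over the smooth part of $\Delta$ are pairs of lines, and all other
fibers have Euler characteristic $2$. Hence $\chi(\widehat\Gamma)=-54$, and
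$\dim H^*(\widehat\Gamma)=16+70=86$. The ranks add up to $86$, so at most one of
them equals $16$.
\end{proof}

\subsubsection{}
Return to the factorization, and let $C$ be an invariant irreducible center of
positive genus. The group $A$ acts faithfully on $C$, hence so does $G$. Since
$S_4$ is not metabelian, the genus is at least $2$.

Blowing up a curve multiplies the intermediate Jacobian by the Jacobian of the
curve, and a principally polarized abelian variety splits uniquely into
indecomposable factors \cite{CG}. By the Torelli theorem, $J(C)$ with its
$G$-action determines the $G$-curve $C$. The intermediate Jacobians of both
ends of the chain vanish. So each $G$-curve $C$ is blown up as many times as it
is blown down, and its contributions to $\Phi$ cancel.

Lemmas \ref{phi} and \ref{values} now give
\[
2=4+2a+c\,\Phi(\Gamma).
\]
By \eqref{ac} this means $\Phi(\Gamma)=2$, contrary to Lemma
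\ref{values}(iii). This proves (c) and Proposition \ref{pair}.

\subsection{The case $K_X^2=8$}
Let $X=\FF_k$ with $k\geq2$. The finite group $G$ preserves a section disjoint
from the negative one. So $X$ is $G$-birational to the total space of a
$G$-line bundle of degree $k$ on $\PP^1$. The canonical bundle of $\PP^1$ has an
invariant rational section, so we may change the degree by any even number.
Degree $-1$ gives a linear representation. Degree $0$ gives
$\PP^1\times\PP^1$ with $G=G'$ and a fixed point on the second factor. So (a)
follows from (b).

Now let $X=\PP^1\times\PP^1=\PP(V_1)\times\PP(V_2)$. Note that $2\alpha_i=0$.

\subsubsection{}\label{equal}
Suppose that $\ell<\infty$. By (F3), $\Am(X,G)$ is cyclic and its restriction
to $G'$ is $\Am(X,G')=\langle\alpha_1,\alpha_2\rangle$. For $G=G'$ this is the
condition in (b). If $G\neq G'$, the restriction is generated by
$\alpha_1+\alpha_2$. The classes $\alpha_i$ are conjugate, so if one is
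non-zero, both are. In that case $\alpha_1=\alpha_1+\alpha_2$, which is absurd.
Hence $\alpha_1=\alpha_2=0$.

Conversely, suppose that $G=G'$ and $\alpha_1=\alpha_2$, or that $G\neq G'$ and
$\alpha_1=\alpha_2=0$. Then $G$ acts on $\PP(V_1\oplus V_2)$ compatibly with its
action on $X$; in the second case take $V_1\oplus V_2=\Ind_{G'}^GV_1$. The
blow-up of the two lines $\PP(V_i)$ is the projectivization of a $G$-vector
bundle of rank $2$ on $X$. This bundle is $\OO\oplus\OO(1,-1)$ in the first
case and $\OO(-1,0)\oplus\OO(0,-1)$ in the second. By (F1),
$X\times\PP^1\sim\PP(V_1\oplus V_2)$.

\subsubsection{}
The remaining case is $G=G'$, $\alpha_1\neq0$, with $V_2$ linear. Let $N$ be
the kernel of the action on $\PP(V_1)$. For any linear representation $U$,
projection to $\PP(V_1)$ exhibits an open subset of
$\PP(V_1\otimes(U\oplus\CC))$ as the total space of $V_1\otimes\OO(1)\otimes U$.
Applying (F1) to the $G/N$-bundle $V_1\otimes\OO(1)$, we get
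\begin{equation}\label{tensor}
\PP(V_1\otimes(U\oplus\CC))\sim\PP(V_1)\times U\times U.
\end{equation}
For $U=V_2$ the right side is $\sim X\times\PP^3$, so $\ell\leq5$. If $V_2$ is
reducible or $N=1$, then $X\sim\PP(V_1)\times U$ for a character $U$, and
\eqref{tensor} gives $\ell\leq3$. So assume that $V_2$ is irreducible and
$N\neq1$.

Every non-trivial normal subgroup $N'$ of $G$ inside $N$ contains a normal
subgroup $C$ of $G$ of odd prime order. Indeed, $N'$ acts linearly on $V_2$ and
faithfully on $\PP(V_2)$, so it contains no $\ZZ_2^2$. Hence it is cyclic, or
dihedral of twice odd order. It is not a $2$-group, since its involution would
be central in $G$ and would act on $V_2$ as a scalar. So its elements of odd
order form a non-trivial cyclic characteristic subgroup.

The group $G$ exchanges the two fixed points of $C$ on $\PP(V_2)$. So it acts
on $\PP(V_2)$ as a dihedral group of order at least $6$. The subgroup $G_0$
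centralizes $C$, the other elements invert $C$, and $V_2=\Ind_{G_0}^G\eta$ for
a character $\eta$. Let $\widetilde G=G\times_{PGL_2}SL_2$, formed using the
first factor, and let $\widetilde G_0$ be the preimage of $G_0$.

\subsubsection{The subcase $\alpha_1|_{G_0}=0$}
There is a character $\psi$ of $\widetilde G_0$ with $\psi(-1)=-1$. Replacing it
by an odd power, we may assume that its order is a power of $2$. Put
$U=\Ind\psi$ and $U'=\Ind(\psi\eta)$. Both have class $\alpha_1$. Multiplying
coordinates gives
\[
\PP(V_2)\times\PP(U)\sim\PP(U')\times\PP(U).
\]
The action on $X'=\PP(V_1)\times\PP(U')$ is faithful. Otherwise its kernel would
contain a subgroup $C$ as above. But $C$ acts trivially on $\PP(U)$ and
non-trivially on $\PP(V_2)$, hence non-trivially on $\PP(U')$.

Apply (F1) to the $G$-bundle $U\otimes\OO(1,0)$ on $X$ and on $X'$. With
\ref{equal} this gives
\[
X\times\PP^1\sim X\times\PP(U)\sim X'\times\PP(U)\sim X'\times\PP^1
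\sim\PP(V_1\oplus U').
\]
So $\ell\leq3$.

\subsubsection{The subcase $\alpha_1|_{G_0}\neq0$}
This is condition (Q). If $X\times\PP^m\sim\PP(V)$, then $V$ has class
$\alpha_1$, so $\dim V$ is even. Thus $\ell$ is $3$ or $5$.

Let $Y\sim X\times\PP^1$ be smooth and projective. By (F3), $G_0$ has no fixed
point on $Y$. Let $\Gamma\subset Y$ be an invariant irreducible rational curve,
possibly singular. Then $C$ acts trivially on $\Gamma$, since otherwise $G_0$
would fix the two fixed points of $C$ on the normalization. The component of
$Y^C$ containing $\Gamma$ is invariant. Its normal weights come in pairs
$\psi,\psi^{-1}$ of distinct characters, so its codimension is even. Hence this
component is $\Gamma$. In particular such curves are smooth, and their number
$c(Y)$ is finite.

Blow up an invariant center. An invariant rational curve upstairs maps onto
one downstairs, as there are no fixed points. If $\Gamma$ is a component of
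the center, the fixed locus of $C$ above it consists of two disjoint sections
exchanged by $G$. So no invariant rational curve lies above $\Gamma$. If
$\Gamma$ is not in the center, exactly one does. By \eqref{s}, the number
$s(Y)+2c(Y)$ is therefore a birational invariant.

On $X\times\PP^1$ the fixed locus of $C$ consists of two surfaces, so the
invariant equals $8$. Now let $\dim V=4$. The subgroup $C$ lifts uniquely to
$\widetilde G$. Its eigenspaces in $V$ are projective representations of $G_0$
of class $\alpha_1|_{G_0}\neq0$, so they have even dimension. Hence there are
two of them, with characters $\psi\neq\psi^{-1}$. The fixed locus of $C$ on
$\PP(V)$ is a pair of lines exchanged by $G$, and the invariant equals $4$. So
$\ell=5$. Theorem \ref{thm} is proved.

\subsection{Commentary}
The binary dihedral series is non-empty for every odd $n\geq5$
\cite[\S8]{Pr}. For it we have shown only that $\ell\geq4$. Our counts do not
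extend to fourfolds, where surfaces occur as centers. The surface $X_4$, which
is birational to the analogous conic bundle with $n=3$, shows that the
obstruction of \ref{lower} can indeed vanish there. On the other hand, the
construction for $X_4$ uses that the polynomials $1+\lambda x^{\pm1}$ span
hyperplanes in $\CC[x]/(x^3-1)$, and this is special to $n=3$. This series is
now the only case in which it is not known whether a finite subgroup of
$Cr_2(\CC)$ is stably linearizable.

\end{document}
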